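\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\title{The Weyl principle for tensor structures and special holonomy.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\ca{{\cal A}} \def\cb{{\cal B}} \def\ce{{\cal E}} \def\cf{{\cal F}}
\def\cg{{\cal G}} \def\ct{{\cal T}} \def\cv{{\cal V}}
\def\pr{\partial}
\def\qed{ Q.E.D. }
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\maketitle \setcounter{section}{-1}
\begin{abstract}
Weyl's theorem on tubes is extended to Riemannian manifolds equipped
with closed forms, or with tensor fields whose Young diagrams have two
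columns, and to all their submanifolds. The resulting valuations form
an algebra. For K\"ahler, Calabi-Yau, hyperk\"ahler, $G_2$ and
$Spin(7)$ manifolds it is isomorphic to the algebra of invariant
valuations on the tangent space. The volume of a tube about any real
submanifold of a complex or quaternionic space form is determined by
the induced structure. For cubic forms the principle fails.
\end{abstract}

\section{Introduction.}
The aim of this paper is to extend Weyl's theorem on tubes from
Riemannian metrics to a wide class of geometric structures. To a
Riemannian manifold carrying additional tensor fields we attach a
canonical algebra of valuations, compatible with restriction to every
submanifold. We determine this algebra for several holonomy groups,
and we give an application to volumes of tubes.

We begin with the background. A {\itshape smooth valuation} on an
$n$-dimensional manifold $M$ is a functional on compact submanifolds
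with corners $A\subset M$ of the form
\begin{equation}\label{val}
\mu(A)=\int_A\varphi+\int_{N(A)}\omega .
\end{equation}
Here $N(A)$ is the normal cycle of $A$ in the cosphere bundle, and
$\varphi,\omega$ are complex valued forms of degrees $n$ and $n-1$,
twisted by the orientation of $M$. The space of smooth valuations is
denoted by $\cv(M)$. For a vector space $V$ the translation invariant
ones form a space $Val^{sm}(V)=\oplus_k Val_k^{sm}(V)$, graded by the
degree of homogeneity.

Alesker \cite{alesker-mult} multiplied valuations on $V$ by forming
their exterior product on $V\times V$ and restricting it to the
diagonal. By its construction this product commutes with restriction
to subspaces. It was carried over to manifolds by Alesker and Fu
\cite{alesker-fu}. If a compact group $G$ acts transitively on the unit
sphere of $V$, the $G$-invariant elements form a finite dimensional
subalgebra $Val^G(V)$ (\cite{alesker-mult}, Theorem 0.9).

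Weyl \cite{weyl-tubes} proved that the volume of a thin tube about a
submanifold of Euclidean space depends only on the induced metric. In
modern terms, the restrictions of the intrinsic volumes to a
submanifold are intrinsic. Combining this with the Nash embedding
theorem, Alesker obtained a copy of $Val^{O(n)}(\RR^n)$ in $\cv(M)$ for
every Riemannian $M$, compatible with isometric immersions (see
\cite{fu-wannerer}). A statement of this kind is called a {\itshape Weyl
principle}.

The problem of deciding which geometries obey the Weyl principle has
been studied one geometry at a time. Versions of it hold for contact
\cite{faifman} and pseudo-Riemannian \cite{bfs-pseudo} manifolds, and it
fails for Finsler manifolds \cite{fw-finsler}. The work closest to ours
is by Bernig, Fu, Solanes and Wannerer \cite{bfsw}. Answering a question
of Alesker, they constructed a copy of $Val^{U(m)}(\CC^m)$ in $\cv(M)$
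for every K\"ahler manifold $M$, compatible with restriction to
{\itshape complex} submanifolds. To our knowledge two questions have
remained open. Is there a Weyl principle for arbitrary real
submanifolds of a K\"ahler manifold, or even of $\CC P^m$? Is there one
for the groups $SU(m)$, $Sp(m)$, $G_2$ and $Spin(7)$? We answer both
affirmatively, by means of one general theorem.

A covariant $p$-tensor is said to be of {\itshape type} $\lambda$ if it
lies in the isotypic component of the Young diagram $\lambda$ under the
symmetric group $S_p$. Thus exterior forms correspond to diagrams with
one column. We fix diagrams $\lambda_1,\dots,\lambda_s$, {\itshape each
with at most two columns}. Let $\ct(V)$ be the space of tuples
$T=(T_1,\dots,T_s)$ of real tensors on $V$ of these types.

\begin{definition}
A {\itshape geometry} is a Riemannian manifold $(M,g)$ with a smooth
section $T$ of $\ct(TM)$ such that $T_j$ is closed whenever $\lambda_j$
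has one column. A {\itshape morphism} of geometries is an immersion
$f:M'\to M$ with $f^*g=g'$ and $f^*T=T'$. A {\itshape flat geometry}
$(V,T)$ is a Euclidean space $V$ with a constant $T\in\ct(V)$.
\end{definition}

No algebraic or differential relation between $g$ and $T$ is assumed.
In particular every submanifold of a geometry is a geometry.

\begin{definition}\label{defA}
Let $\ca_k$ be the space of families $\phi$ which assign to each flat
geometry a valuation $\phi_{V,T}\in Val_k^{sm}(V)$ in such a way that

a) for each $V$, $T\mapsto\phi_{V,T}$ is a polynomial map into a finite
dimensional subspace;

b) $j^*\phi_{V,T}=\phi_{V',j^*T}$ for every linear isometric embedding
$j:V'\to V$.

The product of valuations makes $\ca=\oplus_k\ca_k$ a graded algebra.
\end{definition}

\begin{example}
(1) If $s=0$, then $\ca$ is spanned by the intrinsic volumes, by
Hadwiger's theorem.

(2) If $T$ is a 2-form, then $\ca_2$ contains an element whose
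restriction to a plane with orthonormal basis $e_1,e_2$ is
$T(e_1,e_2)^2$ times the area.
\end{example}

Our main result says that compatibility with linear subspaces implies
compatibility with all submanifolds.

\begin{theorem}\label{main}
Let $\phi\in\ca$. There is a unique way to assign to every geometry $M$
a valuation $\phi_M\in\cv(M)$ so that $\phi_M=\phi_{V,T}$ for a flat
geometry $M=(V,T)$, and
$$f^*\phi_M=\phi_{M'}\quad\mbox{for every morphism } f:M'\to M.$$
The map $\phi\mapsto\phi_M$ is a homomorphism of algebras
$\ca\to\cv(M)$.
\end{theorem}

The assumption on the columns cannot be dropped: the theorem is false
for symmetric cubic forms (Proposition \ref{cubic}).

Next let $G\subset O(V)$ be one of the following groups, and let
$\omega=(\omega_1,\dots,\omega_s)$ be the indicated $G$-invariant forms
on $V$.
\begin{center}
\begin{tabular}{ll}
$U(m)$ & the K\"ahler form\\
$SU(m)$, $m\geq 2$ & the K\"ahler form and the real and imaginary parts\\
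 & of the holomorphic volume form\\
$Sp(m)$ & the three K\"ahler forms\\
$G_2$ & the associative 3-form and its Hodge dual\\
$Spin(7)$ & the Cayley 4-form
\end{tabular}
\end{center}
By a {\itshape manifold with holonomy in} $G$ we mean a Riemannian
manifold with parallel forms such that each tangent space is isomorphic
to $(V,\omega)$. It is a geometry, since parallel forms are closed.

\begin{theorem}\label{hol}
Let $M$ be a manifold with holonomy in $G$. There is a unique
homomorphism of algebras
$$\iota_M:Val^G(V)\to\cv(M)$$
with $\iota_M(\phi_{V,\omega})=\phi_M$ for all $\phi\in\ca$. It is
injective. For every $\psi\in Val^G(V)$ and every immersion $f:M'\to M$,
the valuation $f^*\iota_M(\psi)$ depends only on $\psi$ and on the
metric and the forms induced on $M'$.
\end{theorem}

For $G=U(m)$ and holomorphic $f$ this gives a subalgebra with the
properties stated in Theorem A of \cite{bfsw}.

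Our last theorem is about tubes. Let $X$ be a simply connected complex
space form with K\"ahler form $\omega$, or a simply connected
quaternionic space form. In the second case let
$Q\subset\wedge^2T^*X$ be the oriented parallel bundle of rank 3 spanned
by the local K\"ahler forms. Let $\Gamma$ be the group of isometries
preserving $\omega$, respectively $Q$. We say that immersions
$f_1,f_2:M\to X$ {\itshape induce the same structure} if
$f_1^*g=f_2^*g$ and

(i) in the complex case, $f_1^*\omega=f_2^*\omega$;

(ii) in the quaternionic case, there is an isomorphism
$f_1^*Q\to f_2^*Q$ of oriented Euclidean bundles with connection which
commutes with the natural maps to $\wedge^2T^*M$.

\begin{theorem}\label{tubes}
If $f_1,f_2$ induce the same structure, then $f_1^*\mu=f_2^*\mu$ for
every $\Gamma$-invariant $\mu\in\cv(X)$. In particular, if $M$ is
compact and $f_1,f_2$ are embeddings, the $r$-tubes about $f_1(M)$ and
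$f_2(M)$ have equal volumes for all small $r$.
\end{theorem}

Intrinsic tube formulas were known for special submanifolds, such as
complex submanifolds and curves \cite{gray}, \cite{gray-vanhecke}. For
arbitrary submanifolds of complex space forms, Bernig, Fu and Solanes
\cite{bfs} expressed the tube volume through invariant valuations.
Theorem \ref{tubes} shows that these valuations are intrinsic. We do not
treat the Cayley plane, and Theorem \ref{hol} does not cover the
holonomy group $Sp(m)Sp(1)$.

We outline the proofs. Since the product of \cite{alesker-mult}
commutes with restrictions, it can be computed in any flat space
containing the manifold. Such a space is obtained from two
maps: one realizes the tensors, and a second one supplies
the rest of the metric. There is no Nash theorem within K\"ahler
geometry, but we allow arbitrary constant tensors on the target. (A
continuation by polynomiality, in the curvature tensor, is also used in
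\cite{bfsw}.) The main point is to show that the result does not depend
on the embedding. For this we take a fibrewise Fourier transform of the
forms defining a valuation, which turns restriction into substitution.
Such transforms go back to Mathai and Quillen \cite{mq}, and Faifman and
Wannerer \cite{fw-fourier} applied one to translation invariant
valuations. The algebra in which we substitute, with its two
differentials, is that of Kochan and \v{S}evera \cite{ks}; it was used
for the Chern-Gauss-Bonnet theorem by Berwick-Evans \cite{be}.

Section 1 introduces symbols of valuations. Theorems \ref{main},
\ref{hol} and \ref{tubes} are proved in Sections 2, 3 and 4
respectively. Section 5 contains the counterexample and some open
cases. A technical lemma is proved in the Appendix.

\section{Symbols of valuations.}
We use four known facts. Below $V$ is an $n$-dimensional Euclidean
space, $S$ is the unit sphere of $V^*$, and $\alpha=\xi\cdot dx$ is the
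Liouville form.

(V1) The spaces $\cv(U)$, $U\subset M$ open, form a sheaf of algebras.
Pull-back under an immersion is a homomorphism of algebras
(\cite{alesker-II}, \cite{alesker-fu}, \cite{alesker-ig}).

(V2) For $k<n$ each element of $Val_k^{sm}(V)$ has the form (\ref{val})
with $\varphi=0$ and a translation invariant form $\omega$ of bidegree
$(k,n-1-k)$ on $V\times S$ \cite{alesker-I}. The space $Val_n^{sm}(V)$
is spanned by the volume.

(V3) For such $\omega$ there is a unique form $\alpha\wedge\gamma$ for
which $d(\omega+\alpha\wedge\gamma)$ is a multiple of $\alpha$ (Rumin).
The valuation vanishes if and only if $\omega+\alpha\wedge\gamma$ is
closed and $\int_S\omega=0$ (Bernig and Br\"ocker \cite{bb}).

(V4) There is a filtration
$\cv(M)=W_0\supset\dots\supset W_{n+1}=0$, where $\mu\in W_k$ means that
$\mu(x+tA)=O(t^k)$ as $t\to+0$, in local coordinates, for all $x$ and
$A$. The {\itshape leading term} $\lim t^{-k}\mu(x+tA)$ is a well defined
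element of $Val_k^{sm}(T_xM)$. It vanishes at all $x$ if and only if
$\mu\in W_{k+1}$ (\cite{alesker-mult}, Section 3; \cite{alesker-II}).

We also need the characteristic cycle $CC(A)\subset T^*M$. It is the
union of the zero section over $A$ and the cone over $N(A)$. It is a
conic Lagrangian cycle, natural under diffeomorphisms, and its
orientation changes sign with that of $M$. For
$A\subset\RR^n\subset\RR^N$, the cycle of $A$ in $\RR^N$ is the product
of its cycle in $\RR^n$ with $(\RR^{N-n})^*$, up to a sign depending only
on $n$ and $N$.

Let $U\subset\RR^n$ be open. Denote by $\cb(U)$ the algebra of smooth
functions $P(x,v)$ on $U\times\RR^n$ with values in the complex exterior
algebra on generators $a^1,\dots,a^n,b^1,\dots,b^n$. The {\itshape
bidegree} of an element is the pair of its degrees in $a$ and in $b$.
The odd derivations
$$d_1=\sum_j\Big(a^j\frac{\pr}{\pr x^j}+v^j\frac{\pr}{\pr b^j}\Big),\qquad
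d_2=\sum_j\Big(b^j\frac{\pr}{\pr x^j}-v^j\frac{\pr}{\pr a^j}\Big)$$
anticommute and have square zero, and $a=d_1x$, $b=d_2x$, $v=d_1d_2x$.
For a smooth map $f:U\to U'$ and $P=P(x,v,a,b)\in\cb(U')$ we put
\begin{equation}\label{pull}
f^*P=P(f,\,d_1d_2f,\,d_1f,\,d_2f).
\end{equation}
Here $d_1f=df(a)$, $d_2f=df(b)$, and
$d_1d_2f=df(v)+\sum\pr_k\pr_lf\,a^kb^l$. The nilpotent last term is
substituted by Taylor's formula. The map $f^*$ is a homomorphism of
algebras. It commutes with $d_1$ and $d_2$, as one checks on the
coordinates $x,v,a,b$, and hence it is functorial in $f$.

\begin{definition}
A {\itshape symbol} is an element $P\in\cb(U)$ which decays rapidly in
$v$ with all derivatives, locally uniformly in $x$. It defines a form on
$T^*U$ and a functional by
\begin{equation}\label{fourier}
\Omega_P=c_n\int_{\RR^n}dv\int db\;
e^{\,i(\xi\cdot v+d\xi\cdot b)}\,P(x,v,dx,b),\qquad
\mu_P(A)=\int_{CC(A)}\Omega_P .
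\end{equation}
The Berezin integral $\int db$ takes the coefficient of $b^1\cdots b^n$.
The constant $c_n$ is chosen so that $\mu_P(\{x\})=P(x,0,0,0)$, which is
possible by Fourier inversion.
\end{definition}

The form $\Omega_P$ decays rapidly in $\xi$. Integrating it along the
rays of the fibres, we see that $\mu_P$ is a smooth valuation. Only the
terms of $P$ of bidegrees $(k,k)$ contribute to $\mu_P$.

\begin{proposition}\label{natural}
If $f:U\to U'$ is an embedding and $P$ is a symbol on $U'$, then $f^*P$
is a symbol and $f^*\mu_P=\mu_{f^*P}$.
\end{proposition}
{\bf Proof.} The decay of $f^*P$ follows from the injectivity of $df$.
By (V1) the formula is local. So it suffices to consider diffeomorphisms
and the inclusion $\RR^n\subset\RR^N$.

Let $f$ be a diffeomorphism, and let $\eta$ be the fibre coordinate on
$T^*U'$. The cotangent lift of $f$ is given by
$\xi_j=\sum_l\eta_l\,\pr_jf^l$. Put $v'=d_1d_2f$ and $b'=d_2f$, with
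$a=dx$. Differentiating the formula for $\xi_j$, we get
$$\xi\cdot v+d\xi\cdot b=\eta\cdot v'+d\eta\cdot b'.$$
Now substitute $v',b'$ for the variables of integration in $\Omega_P$.
The Berezin integral acquires the factor $(\det df)^{-1}$, and the
Lebesgue integral acquires the factor $|\det df|$. The nilpotent shift in
$v'$ has no effect, because derivatives of rapidly decaying functions
have integral zero. Thus the cotangent lift takes $\Omega_P$ to
$\Omega_{f^*P}$ times the sign of $\det df$. The same sign appears in
the orientation of the characteristic cycle.

For the inclusion, let double primes mark the last $N-n$ coordinates. On
$CC(A)\times(\RR^{N-n})^*$ we have $x''=0$ and $dx''=0$. Only terms
containing all the differentials $d\xi''$ contribute to the integral.
These take all the generators $b''$ from the exponential, so in $P$ we
may put $b''=0$. Integration over $\xi''$ then puts $v''=0$, by Fourier
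inversion. Hence $f^*\mu_P=c\,\mu_{f^*P}$, where $c$ depends only on $n$
and $N$. Evaluation at a point gives $c=1$. \qed

We can therefore speak of symbols on a manifold, and Proposition
\ref{natural} holds for all immersions.

\begin{lemma}\label{leading}
Suppose that $P$ has only terms of bidegrees $(j,j)$ with $j\geq k$.
Then $\mu_P\in W_k$. Its leading term at $x$ is defined by the part of
$P$ of bidegree $(k,k)$, with the coefficients frozen at $x$.
\end{lemma}
{\bf Proof.} The cycle $CC(x+tA)$ is the image of $CC(A)$ under
$(y,\xi)\mapsto(x+ty,\xi)$. This map multiplies each $dx^l$ by $t$. \qed

Let $\cg(V)$ be the space of symbols on $V$ which do not depend on $x$
and are products of $e^{-|v|^2}$ with a polynomial in $v,a,b$. Let
$\cg_k(V)$ be its part of bidegree $(k,k)$. By Proposition
\ref{natural}, $P\mapsto\mu_P$ is an $O(V)$-equivariant map
$\cg_k(V)\to Val^{sm}_k(V)$. The operators
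$$D_1=\sum_j v^j\frac{\pr}{\pr b^j},\qquad
D_2=\sum_j a^j\frac{\pr}{\pr v^j},\qquad
D_3=\sum_j b^j\frac{\pr}{\pr v^j}$$
act on $\cg(V)$ and commute with $O(V)$. A vector is called {\itshape
$O(V)$-finite} if its orbit spans a finite dimensional space.

\begin{lemma}\label{gauss}
Let $\dim V\geq2$.

(i) Every $O(V)$-finite element of $Val_k^{sm}(V)$ equals $\mu_P$ for
some $P\in\cg_k(V)$.

(ii) $\mu_{D_iP}=0$ for all $P\in\cg(V)$ and $i=1,2,3$.

(iii) If $P\in\cg_k(V)$ and $\mu_P=0$, then $P=\sum_iD_iP_i$ with
$P_i\in\cg(V)$.
\end{lemma}
The proof is postponed to the Appendix.

\begin{corollary}\label{invariant}
If a compact group $G\subset O(V)$ is transitive on the sphere, then
$P\mapsto\mu_P$ maps $\cg_k(V)^G$ onto $Val_k^G(V)$.
\end{corollary}
{\bf Proof.} The space $Val^G(V)$ is finite dimensional. It is preserved
by the projections onto the $O(V)$-isotypic components, so its elements
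are $O(V)$-finite. Apply Lemma \ref{gauss}(i) and average over $G$. \qed

\section{The Weyl principle.}
For a $p$-tensor field $T$ and a word $u=(u_1,\dots,u_p)$ in the letters
$v,a,b$ we write
$$T(u)=\sum T_{j_1\dots j_p}\,u_1^{j_1}\cdots u_p^{j_p}.$$
We call $g(u_1,u_2)$ and $T_j(u)$ the {\itshape basic expressions}. A
{\itshape universal symbol} $F$ is a formal product of $e^{-g(v,v)}$ with
a polynomial in the basic expressions. On a flat geometry it has a value
$F(V,T)\in\cg(V)$. The operators $D_i$ act on universal symbols by the
Leibniz rule, and this action commutes with taking values. If $F$ has
bidegree $(k,k)$, then $\phi_{V,T}=\mu_{F(V,T)}$ defines an element of
$\ca_k$, by Proposition \ref{natural}. There is a converse.

\begin{lemma}\label{represent}
For $\phi\in\ca_k$ and any $N\geq1$ there is a universal symbol $F$ of
bidegree $(k,k)$ such that $\phi_{V,T}=\mu_{F(V,T)}$ whenever
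$\dim V\leq N$.
\end{lemma}
{\bf Proof.} Let $Z=\RR^N\oplus\RR^N$. The valuations $\phi_{Z,T}$ span a
finite dimensional $O(Z)$-module. By Lemma \ref{gauss}(i) and complete
reducibility, this module has an equivariant linear lift to $\cg_k(Z)$.
So $\phi_{Z,T}=\mu_{P(T)}$, where $e^{|v|^2}P(T)$ is an $O(Z)$-invariant
polynomial in $T,v,a,b$. By the first fundamental theorem for the
orthogonal group \cite{weyl-groups}, it is a linear combination of
complete contractions of copies of $T_j,v,a,b$. Discard every term in
which two indices belonging to the tensors $T_j$ are contracted with each
other. What remains is a universal symbol $F$.

All our identities are polynomial in $T$, so they extend to complex
valued tensors. Let $V=\RR^N\oplus0$ and $T\in\ct(V)$. Define
$$\pi:Z\to V\otimes\CC,\qquad \pi(x,y)=x+iy,\qquad \tilde T=\pi^*T .$$
The covectors pulled back by $\pi$ are mutually orthogonal for the
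complex bilinear extension of the metric. Hence the discarded terms
vanish at $\tilde T$, and $P(\tilde T)=F(Z,\tilde T)$. Since
$\tilde T|_V=T$, Definition \ref{defA} b) and Proposition \ref{natural}
give
$$\phi_{V,T}=\phi_{Z,\tilde T}|_V=\mu_{F(Z,\tilde T)}|_V=\mu_{F(V,T)}.$$
A flat geometry of smaller dimension is a subspace of one of dimension
$N$, so the identity holds for it too. \qed

The next lemma is where the number of columns matters.

\begin{lemma}\label{columns}
Let $\lambda$ be a diagram with $p$ boxes and at most two columns. Let
$u$ be a word of length $p$ containing the letter $v$ exactly $q$ times.
There are constants $c_{D,w}$ such that
\begin{equation}\label{universal}
T(u)=\sum_{D,w}c_{D,w}\,D\big(T(w)\big)
\end{equation}
for all constant tensors $T$ of type $\lambda$ in all dimensions. Here
$w$ runs over words in $a,b$ only, and $D$ runs over products of $q$
operators from $\{d_1,d_2\}$.
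\end{lemma}
{\bf Proof.} Let $L=\CC^{1|2}$ be the superspace with even basis vector
$v$ and odd basis vectors $a,b$. Let $L_1$ be the span of $a,b$. The Lie
superalgebra $\mathfrak{gl}(1|2)$ acts on $L^{\otimes p}$, and $S_p$ acts
by permutations with the sign rule. Let $e_\lambda$ be the central
idempotent of $\lambda$. By the Schur-Weyl duality of Berele, Regev and
Sergeev \cite{br}, $e_\lambda L^{\otimes p}$ is a direct sum of copies of
one irreducible $\mathfrak{gl}(1|2)$-module.

Its part of degree zero in $v$ is $e_\lambda L_1^{\otimes p}$. As $L_1$
is odd of dimension two, this part is non-zero exactly when $\lambda$ has
at most two columns. Thus it meets every copy, and it generates
$e_\lambda L^{\otimes p}$. Grade $\mathfrak{gl}(1|2)$ by the change of the
degree in $v$. The part of degree $-1$ kills $e_\lambda L_1^{\otimes p}$,
and the part of degree $0$ preserves it. The part of degree $1$ is
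spanned by $d_1:b\mapsto v$ and $d_2:a\mapsto-v$. By the
Poincar\'e-Birkhoff-Witt theorem we obtain
$e_\lambda u=\sum c_{D,w}D(w)$ with $D,w$ as in the statement.

Finally, for constant $T$ the map $u\mapsto T(u)$ commutes with $d_1$ and
$d_2$. If $T$ has type $\lambda$, then $T(u)=T(e_\lambda u)$. \qed

The metric is a tensor with two columns, so the lemma applies to it. For
example $g(v,v)=-d_1d_2\,g(a,b)$.

\begin{corollary}\label{intrinsic}
Let $f$ be a morphism from a geometry $M$ to a flat geometry $(V,T)$, and
let $F$ be a universal symbol. Then the symbol $F(M):=f^*F(V,T)$ depends
only on the geometry $M$, and not on $f$ or $(V,T)$.
\end{corollary}
{\bf Proof.} For a word $w$ in $a,b$ we have $f^*(T_j(w))=(f^*T_j)(w)$ by
(\ref{pull}). Since $f^*$ commutes with $d_1$ and $d_2$, formula
(\ref{universal}) gives
\begin{equation}\label{onM}
f^*\big(T_j(u)\big)=\sum_{D,w}c_{D,w}\,D\big((f^*T_j)(w)\big).
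\end{equation}
The same holds for $g$. Thus the pull-back of each basic expression is
determined by $f^*g$ and $f^*T$. \qed

\begin{lemma}\label{nash}
Every point of a geometry has a neighborhood $U$ admitting a morphism to
a flat geometry.
\end{lemma}
{\bf Proof.} Let $U$ be a coordinate ball. Call a tensor field {\itshape
induced} if it is a finite sum of products
$dh_1\otimes\dots\otimes dh_p$ with $h_i\in C^\infty(U)$. This class is
stable under permutations of the indices.

A closed form is induced, since it equals
$d(\sum h_I\,dx^I)=\sum dh_I\wedge dx^I$. For symmetric products of
1-forms we have the identity
$$2h\,dy\cdot dz=d(hy)\cdot dz+d(hz)\cdot dy-dh\cdot d(yz).$$
It shows that any tensor field symmetric in its first two indices is
induced. If $\lambda$ has two columns, it is not the diagram of the sign
representation. Then $e_\lambda$ lies in the two-sided ideal of
$\RR[S_p]$ generated by $1+(12)$. So a field of type $\lambda$ is a linear
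combination of permutations of fields symmetric in the first two
indices, and it is induced as well.

Taking all the functions which occur as coordinates, we get a map
$f_1:U\to V_1$ and constant tensors on $V_1$ whose pull-backs are the
$T_j$. After applying $e_{\lambda_j}$ they have the required types.
Shrink $U$ and choose a scalar product $g_1$ on $V_1$ so small that
$g-f_1^*g_1$ is positive definite. By Nash's theorem \cite{nash} this
metric is induced by a map $f_2$ to a Euclidean space $V_2$. Give
$V_1\times V_2$ the product metric and the tensors pulled back from
$V_1$. The restriction of $f_1\times f_2$ to the diagonal of $U\times U$
is the required morphism. \qed

{\bf Proof} of Theorem \ref{main}. If $f:U\to(V,T)$ is as in Lemma
\ref{nash}, we are forced to put
$$\phi_M|_U=f^*\phi_{V,T}.$$
This proves uniqueness. To prove existence we may assume that
$\phi\in\ca_k$. Given two such morphisms on the same open set, choose $F$
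as in Lemma \ref{represent}, with $N$ at least the dimension of both
targets. By Proposition \ref{natural} and Corollary \ref{intrinsic}, both
pull-backs equal $\mu_{F(U)}$. By (V1) the local definitions glue to a
valuation $\phi_M$.

If $M'\to M$ is a morphism, its composition with $f$ is again a morphism
to a flat geometry. This gives compatibility with morphisms. Lastly
$(\phi\cdot\psi)_{V,T}=\phi_{V,T}\cdot\psi_{V,T}$ by definition, and
$f^*$ is multiplicative. Hence $(\phi\cdot\psi)_M=\phi_M\cdot\psi_M$.
\qed

\section{Manifolds with special holonomy.}
Let $G$ and $(V,\omega)$ be as in Theorem \ref{hol}. We regard the Lie
algebra $\mathfrak g$ of $G$ as a subspace of $\wedge^2V^*$. Let
${\cal R}(\mathfrak g)\subset Sym^2\mathfrak g_\CC$ be the space of
complex tensors satisfying the first Bianchi identity. The curvature
tensor of a manifold with holonomy in $G$ lies in this space at every
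point.

We need two classical results. First, every $G$-invariant tensor on $V$
is a linear combination of permuted tensor products of $g$ and the
$\omega_j$. This is the first fundamental theorem of invariant theory;
see \cite{weyl-groups} for the classical groups and \cite{schwarz} for
$G_2$ and $Spin(7)$. Consequently
\begin{equation}\label{fft}
\cg(V)^G=\{F(V,\omega)\,|\,F\mbox{ is a universal symbol}\}.
\end{equation}
Secondly, for $G=U(m)$ the space ${\cal R}(\mathfrak g)$ is
$Sym^2(\wedge^{1,0})\otimes Sym^2(\wedge^{0,1})$, and for the other four
groups it is an irreducible complex $G$-module (\cite{alekseevskii},
\cite{salamon}).

\begin{lemma}\label{squares}
The space ${\cal R}(\mathfrak g)$ is spanned by tensors $B\otimes B$, where
$B=\ell\wedge\ell'\in\mathfrak g_\CC$ is a non-zero decomposable 2-form.
\end{lemma}
{\bf Proof.} For decomposable $B$ we have $B\wedge B=0$, which is the
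Bianchi identity for $B\otimes B$. For $U(m)$ take $\ell\in\wedge^{1,0}$
and $\ell'\in\wedge^{0,1}$; the products $\ell^2\otimes\ell'^2$ span the
space. In the other cases, by irreducibility, it is enough to find one
such $B$. Each of these groups contains $SU(2)$ acting on $\RR^4$ and
trivially on its orthogonal complement. Its complexified Lie algebra is
$\wedge^2_-\CC^4$, in which any null vector is decomposable. \qed

Let us record a computation. For any Riemannian metric, at the center of
normal coordinates,
\begin{equation}\label{rho}
-d_1d_2\,g(a,b)=|v|^2+\rho(R),\qquad
\rho(R)=-\sum\pr_k\pr_lg_{ij}\;a^kb^la^ib^j .
\end{equation}
The second derivatives of $g_{ij}$ at the center are linear in the
curvature tensor $R$. So $\rho(R)$ is a fixed linear combination of the
expressions $R(u)$, where the word $u$ consists of two letters $a$ and two
letters $b$.

The following proposition is the key step. It says that curvature does
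not destroy any relation which holds on the flat model.

\begin{proposition}\label{relations}
Let $M$ be a manifold with holonomy in $G$, and let $F$ be a universal
symbol. If $F(V,\omega)=0$, then $F(M)=0$.
\end{proposition}
{\bf Proof.} Fix $x\in M$ and normal coordinates at $x$ which identify
$T_xM$ with $(V,\omega)$. The coefficients of $g$ and of the parallel forms
have zero first derivatives at $x$. By (\ref{onM}), a basic expression
containing $v$ at most once has the same value at $x$ as on $V$. The
expressions $\omega_i(u)$ containing $v$ at least twice vanish in every
flat geometry, and hence on $M$. The only remaining expression is
$g(v,v)$. By (\ref{rho}) its value at $x$ is $|v|^2+\rho(R)$. We will
produce this change by a nilpotent shift of $v$ in the flat model.

By Lemma \ref{squares} we can write $R=\sum_{j=1}^rB_j\otimes B_j$ with
$B_j=\ell_j\wedge\ell_j'\in\mathfrak g_\CC$ non-zero. The element
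$\rho_j=\rho(B_j\otimes B_j)$ is a multiple of
$\ell_j(a)\ell_j'(a)\ell_j(b)\ell_j'(b)$. So it is annihilated by each of
these four odd factors, and $\rho_j^2=0$.

Let $y_j,y_j'\in V\otimes\CC$ be dual to $\ell_j,\ell'_j$. As $B_j$
annihilates $\omega_i$, we have
$\ell_j\wedge\iota_{y_j'}\omega_i=\ell_j'\wedge\iota_{y_j}\omega_i$. Hence
$\ell_j\wedge\ell_j'\wedge\iota_{y_j}\omega_i=0$. This means that
$\iota_{y_j}\omega_i$ belongs to the ideal generated by $\ell_j$ and
$\ell_j'$. It follows that
\begin{equation}\label{kill}
\rho_j\,g(y_j,u_2)=0,\qquad \rho_j\,\omega_i(y_j,u_2,\dots,u_p)=0
\qquad\mbox{for } u_2,\dots,u_p\in\{a,b\}.
\end{equation}

Take $v_0\in V$ with $\ell_j(v_0)\neq0$ for all $j$, and define
$$v_j=v_{j-1}+\frac{\rho_j}{2\,\ell_j(v_{j-1})}\;y_j,\qquad j=1,\dots,r.$$
The coordinates of $v_j$ are even elements of the exterior algebra, and
$v_j-v_0$ is nilpotent. So the denominators are invertible. We have
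$g(v_j,v_j)=g(v_{j-1},v_{j-1})+\rho_j$. By (\ref{kill}), no other basic
expression changes when $v_{j-1}$ is replaced by $v_j$. Therefore the
value of $F(M)$ at $(x,v_0)$ is obtained by substituting $v_r$ for $v$ in
$F(V,\omega)$, and it is zero. The admissible $v_0$ are dense in $V$.
\qed

{\bf Proof} of Theorem \ref{hol}. The homomorphism $\ca\to Val^G(V)$,
$\phi\mapsto\phi_{V,\omega}$, is onto by Corollary \ref{invariant} and
(\ref{fft}). We will show that $\phi\mapsto\phi_M$ has the same kernel.
This gives the existence, uniqueness and injectivity of $\iota_M$. The last
assertion then follows from Theorem \ref{main}.

Suppose that $\phi_{V,\omega}=0$. The homogeneous components of $\phi$ have
the same property, so we may assume that $\phi\in\ca_k$. Let
$U\subset M$ admit a morphism to a flat geometry of dimension $N$. Choose
$F$ as in Lemma \ref{represent}. Since $N\geq\dim V$, we have
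$\mu_{F(V,\omega)}=0$. By Lemma \ref{gauss}(iii),
$F(V,\omega)=\sum D_iP_i$. Averaging over $G$ we may take the $P_i$
invariant, and then $P_i=F_i(V,\omega)$ by (\ref{fft}). Put
$$F'=F-\sum_iD_iF_i .$$
By Lemma \ref{gauss}(ii), $F'$ and $F$ define the same valuation on the
$N$-dimensional flat geometry. Hence $\phi_M|_U=\mu_{F'(U)}$. But
$F'(V,\omega)=0$, so $F'(U)=0$ by Proposition \ref{relations}. Thus
$\phi_M=0$.

Now suppose that $\phi_{V,\omega}\neq0$. By the first part we may discard
the homogeneous components of $\phi$ which vanish on $(V,\omega)$. Let
$\phi_k$ be the lowest remaining one. If $F$ has bidegree $(j,j)$, then by
(\ref{pull}) the symbol $F(M)$ has only terms of bidegrees $(l,l)$ with
$l\geq j$, and its part of bidegree $(j,j)$ at $x$ is the value of $F$ on
$T_xM$. By Lemma \ref{leading}, $\phi_M$ lies in $W_k$ and has leading term
$(\phi_k)_{V,\omega}\neq0$. So $\phi_M\neq0$. \qed

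\section{Tubes in space forms.}
Let $X$ and $\Gamma$ be as in Theorem \ref{tubes}. Fix $o\in X$ and put
$V=T_oX$. The stabilizer $H$ of $o$ is $U(m)$ or $Sp(m)Sp(1)$. By an
{\itshape adapted chart} at $y\in X$ we mean a map $\gamma\circ\exp_o$ with
$\gamma\in\Gamma$ and $\gamma(o)=y$.

Let $P_0\in\cg(V)^H$. We define a $\Gamma$-invariant symbol $P$ on $X$ by
requiring its value at the center of each adapted chart to be $P_0$. This
is consistent, since two adapted charts at $y$ differ by an element of $H$.
The symbol is smooth, since $\Gamma\to X$ has smooth local sections.

\begin{lemma}\label{allinv}
Every $\Gamma$-invariant $\mu\in\cv(X)$ equals $\mu_P$ for such a symbol $P$.
\end{lemma}
{\bf Proof.} If $\mu\in W_k$, its leading term at $o$ lies in $Val_k^H(V)$.
By Corollary \ref{invariant} it is defined by some $P_0\in\cg_k(V)^H$. By
Lemma \ref{leading} and homogeneity, $\mu-\mu_P\in W_{k+1}$. Now use
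descending induction on $k$. \qed

{\bf Proof} of Theorem \ref{tubes}. By Lemma \ref{allinv} and Proposition
\ref{natural} it is enough to show that $f_1^*P=f_2^*P$. Fix $x\in M$ and
coordinates on $M$ near $x$.

Let $f$ be one of the two immersions, written in an adapted chart at $f(x)$.
In the complex case let $\omega_1$ be the K\"ahler form. In the quaternionic
case extend the standard frame of $Q$ at the center to a local frame
$\omega_1,\omega_2,\omega_3$ with $\nabla\omega_i=0$ at the center. In both
cases the coefficients of $g$ and $\omega_i$ have zero first derivatives
there. At the point $x$ we have
$$f^*P=P_0(v',a',b'),\qquad v'=d_1d_2f,\quad a'=d_1f,\quad b'=d_2f.$$
The symbol $P_0$ is invariant under $U(m)$, respectively $Sp(m)$. So by
(\ref{fft}) it is the value of a universal symbol. We claim that each basic
expression in $v',a',b'$ is determined by $f^*g$ and the 1-jets of the forms
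$f^*\omega_i$ at $x$.

For expressions containing $v'$ at most once, identity (\ref{universal})
involves at most one derivative. So it is valid at the center of the chart,
and its pull-back (\ref{onM}) proves the claim for them. Next,
$\omega_i(v',v')=0$. Finally, pulling back (\ref{rho}) gives
$$g(v',v')=-d_1d_2\big((f^*g)(a,b)\big)-\rho(R)(a',b').$$
The curvature tensor $R$ of $X$ at $o$ is $H$-invariant, and hence it is a
combination of products of $g$ and the $\omega_i$. So the last term is a
fixed polynomial in basic expressions of $a',b'$. The claim follows.

In the complex case this finishes the comparison of $f_1^*P$ and $f_2^*P$.
In the quaternionic case $H$ acts transitively on the oriented orthonormal
frames of $Q_o$. So we can choose the adapted charts at $f_1(x)$ and $f_2(x)$
in such a way that the standard frames correspond under the given isomorphism
$f_1^*Q\to f_2^*Q$. Both extended frames have zero covariant derivative at
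$x$, so they correspond to first order. Hence $f_1^*\omega_i$ and
$f_2^*\omega_i$ have the same 1-jet at $x$, and again $f_1^*P=f_2^*P$.

It remains to consider tubes. Let $\pi_t$ be the map from the unit sphere
bundle to $X$ which follows a geodesic for time $t$, and let $Y$ be the
geodesic vector field. For a compact submanifold $A$ and small $r$, the volume
of the $r$-tube about $A$ equals
$$vol(A)+\int_{N(A)}\int_0^r\iota_Y\,\pi_t^*(dvol)\;dt .$$
For each fixed $r$ this expression is a $\Gamma$-invariant smooth valuation.
\qed

\section{Further remarks.}
We first show that Theorem \ref{main} does not extend to the diagram
consisting of one row of length three.

\begin{proposition}\label{cubic}
There is a family $\phi_{V,T}\in Val_1^{sm}(V)$, linear in a symmetric cubic
form $T$ and satisfying the conditions of Definition \ref{defA}, with the
following property. For some $T$ and some embedding $f$ of a torus in $V$ one
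has $f^*T=0$ but $f^*\phi_{V,T}\neq0$.
\end{proposition}
Since $\phi_{V,0}=0$, the restriction of $\phi$ is therefore not determined by
the induced metric and cubic form.

{\bf Proof.} Let $\phi_{V,T}$ have the symbol $T(v,a,b)\,e^{-|v|^2}$. Let
$M=\RR^2/2\pi\ZZ^2$, and put $k_1=x^1$, $k_2=x^2$, $k_3=-x^1-x^2$. Embed $M$
in $V=\CC^6$ by $z_j=e^{ik_j}$, $w_j=e^{2ik_j}$, $j=1,2,3$. Using symmetric
products, put
$$T={\rm Re}\,(8\,dz_1dz_2dz_3-dw_1dw_2dw_3).$$
Since $k_1+k_2+k_3=0$, we have $f^*T=0$. The induced metric $g'$ has constant
coefficients, so $f^*(|v|^2)=g'(v,v)$ by (\ref{onM}). Next,
$$d_1z_j=iz_jk_j(a),\quad d_2z_j=iz_jk_j(b),\quad
d_1d_2z_j=z_j\big(ik_j(v)-k_j(a)k_j(b)\big).$$
So the part of bidegree $(2,2)$ in the pull-back of $(dz_1dz_2dz_3)(v,a,b)$ is
$$\frac16\sum_{\sigma\in S_3}k_{\sigma1}(a)k_{\sigma1}(b)k_{\sigma2}(a)k_{\sigma3}(b)
=-a^1b^1a^2b^2 .$$
For $dw_1dw_2dw_3$ it is $16$ times as large. Hence the pulled back symbol has
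the top term $8\,e^{-g'(v,v)}a^1b^1a^2b^2$. As $CC(M)$ is the zero section,
$(f^*\phi_{V,T})(M)$ is a non-zero multiple of $\int_M\int e^{-g'(v,v)}dv\,dx$.
\qed

\begin{remark}
Theorem \ref{main} applies to a quaternionic K\"ahler manifold, with its
parallel 4-form and any parallel tensors with two columns. It gives a canonical
algebra of valuations compatible with all restrictions. We do not know whether
this algebra is isomorphic to $Val^{Sp(m)Sp(1)}$. The proof of Proposition
\ref{relations} does not apply, because Lemma \ref{squares} is not available
for the curvature tensor of $\mathbb{H}P^m$. It would also be interesting to
find a version of Theorem \ref{tubes} for the Cayley plane.
\end{remark}

\appendix
\section{Appendix.}
Here we prove Lemma \ref{gauss}. Put $n=\dim V$ and
$\epsilon=e^{-|\xi|^2/4}$. Let $h_t(x,\xi)=(x,t\xi)$, and let
$E=\xi\cdot\pr/\pr\xi$ be the Euler field. By a {\itshape polynomial form} we
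mean a translation invariant form on $V\times V^*$ with coefficients polynomial
in $\xi$. Such a form $\beta$ has {\itshape weight} $j$ if
$h_t^*\beta=t^j\beta$. Let $\ce$ be the space of products of $\epsilon$ with
polynomial forms. Let $\cf$ be the space of restrictions of polynomial forms to
$V\times S$. It consists exactly of the $O(V)$-finite translation invariant
forms.

The map $P\mapsto\Omega_P$ is an isomorphism $\cg(V)\to\ce$. It takes bidegree
$(k,l)$ in $(a,b)$ to bidegree $(k,n-l)$ in $(dx,d\xi)$. Applying $d$,
$\alpha\wedge$ or $\iota_E$ to (\ref{fourier}) inserts a multiple of
$d\xi\cdot v$, $\xi\cdot dx$ or $\xi\cdot b$ under the integral. Integrating by
parts in $b$ or in $v$, we see that these three operators correspond to
$D_1,D_2,D_3$, up to non-zero constants in each bidegree. Forms in the images of
the three operators have zero integral over a conic Lagrangian cycle. This proves
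part (ii).

Define $J:\ce\to\cf$ by
$$J\Omega=\int_0^\infty(h_t^*\iota_E\Omega)|_{V\times S}\,\frac{dt}{t}.$$
If $\Omega$ has bidegree $(k,n-k)$ with $k<n$, then
$\int_{CC(A)}\Omega=\pm\int_{N(A)}J\Omega$.

\begin{lemma}\label{J}
(a) $J\ce=\cf$ and $J(\alpha\wedge\ce)=\alpha\wedge\cf$.

(b) $J(d\ce)$ contains $d\cf$ and all constant forms in the $dx^j$.

(c) If $\Omega\in\ce$ has positive degree in $d\xi$ and $J\Omega=0$, then
$\Omega\in d\ce+\iota_E\ce$.
\end{lemma}
{\bf Proof.} (a) Let $\beta$ be a polynomial form of some weight, and let
$\Omega=\epsilon\,d|\xi|^2\wedge\beta$. Then $J\Omega$ and
$J(\alpha\wedge\Omega)$ are non-zero multiples of the restrictions of $\beta$ and
$\alpha\wedge\beta$. Conversely, $J(\alpha\wedge\ce)\subset\alpha\wedge\cf$
because $\iota_E\alpha=0$ and $\alpha$ has weight 1.

(b) Cartan's formula gives
\begin{equation}\label{cartan}
J\,d\Theta=-h_0^*\Theta-d\,J\Theta .
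\end{equation}
If $\Theta$ has positive degree in $d\xi$, then $h_0^*\Theta=0$, and by (a) we
get all of $d\cf$. If $\Theta$ is $\epsilon$ times a constant form in the $dx^j$,
then $J\Theta=0$, and we get the constant forms.

(c) Write $\iota_E\Omega=\epsilon\sum_{j\geq1}\beta_j$, where $\beta_j$ has weight
$j$ and $\iota_E\beta_j=0$. Then
$$\iota_E\,d(\epsilon\beta_j)=\epsilon\,(j-|\xi|^2/2)\,\beta_j ,$$
and $J\,d(\epsilon\beta_j)=0$ by (\ref{cartan}). Subtracting
$d(\epsilon\beta_j)/j$ from $\Omega$ replaces $\beta_j$ by $|\xi|^2\beta_j/2j$,
which has weight $j+2$. Repeating this, we may assume that only two consecutive
weights $j,j+1$ occur.

Now $J\Omega=0$ says that a combination of $\beta_j$ and $\beta_{j+1}$ with
positive coefficients vanishes on $V\times S$. The two forms have opposite parity
under $\xi\mapsto-\xi$, so each vanishes there. Being homogeneous and killed by
$\iota_E$, they vanish identically. Thus $\iota_E\Omega=0$. Write
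$\Omega=\epsilon\sum_{j\geq1}\gamma_j$ with $\gamma_j$ of weight $j$. Then
$\iota_E\gamma_j=0$, so $j\gamma_j=\iota_Ed\gamma_j$, and $\Omega\in\iota_E\ce$.
\qed

{\bf Proof} of Lemma \ref{gauss}(i) and (iii). For $k>n$ there is nothing to
prove. For $k=n$ we have $\Omega_P=\epsilon\,q(\xi)\,dx^1\cdots dx^n$ with a
polynomial $q$, and $\mu_P=q(0)\,vol$. This gives (i). If $q(0)=0$, then
$q=\sum\xi_jq_j$. Since $\xi_j\,dx^1\cdots dx^n$ is a multiple of $\alpha$, we get
(iii).

Let $k<n$. By (V2) an $O(V)$-finite valuation is given by a translation invariant
form on $V\times S$. Project this form to the finitely many isotypic components
which occur in the valuation. These components of the space of forms are finite
dimensional, so we obtain a form in $\cf$. Now (i) follows from Lemma \ref{J}(a).

To prove (iii), let $\mu_P=0$ and $\omega=J\Omega_P$. By (V3) the form
$\omega'=\omega+\alpha\wedge\gamma$ is closed and $\int_S\omega'=0$. The term
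$\alpha\wedge\gamma$ is unique. So it depends on $\omega$ linearly, and
equivariantly under motions and dilations of $V$. Hence it belongs to $\cf$ and has
the same bidegree as $\omega$. Contracting it with $\xi\cdot\pr/\pr x$, we may take
$\gamma\in\cf$.

We view $\omega'$ as a closed $\wedge^kV^*$-valued form of degree $n-1-k$ on $S$. If
$k=n-1$ it is constant. Otherwise it is exact, where for $k=0$ we use
$\int_S\omega'=0$. Projecting a primitive to isotypic components, we get
$\omega'\in d\cf$. In either case Lemma \ref{J}(a) and (b) give
$$\omega=J(d\Theta_1+\alpha\wedge\Theta_2),\qquad\Theta_1,\Theta_2\in\ce ,$$
and we may take both summands of bidegree $(k,n-k)$. Lemma \ref{J}(c), applied to
$\Omega_P-d\Theta_1-\alpha\wedge\Theta_2$, shows that
$\Omega_P\in d\ce+\alpha\wedge\ce+\iota_E\ce$. This is (iii). \qed

\end{document}
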